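\documentclass{amsart}
\usepackage{mathtools,enumerate,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
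\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\DeclareMathOperator{\Ht}{ht}

\title[Algebraic independence of dendric beta-expansions]{Algebraic independence of balanced dendric and Arnoux--Rauzy beta-expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $w$ be a balanced dendric word or an arbitrary Arnoux--Rauzy word with algebraic digits. We show that the numbers with $\beta$-expansion~$w$, where $\beta$ runs through all algebraic numbers with $|\beta|>1$, are algebraically independent. When the $d$ letters are counted separately, each base contributes $d-1$ independent numbers, which is optimal. No spectral hypothesis and no recurrence of the directive sequence are needed. The statement about separate letters fails for general dendric words. The main tools are the subspace theorem, Rauzy graphs and the topology of Stein manifolds.
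\end{abstract}

\maketitle

\section{Introduction and main result}
The digits of an irrational algebraic number are not expected to follow a simple rule. For an infinite word $w=w_0w_1\cdots$ over a finite alphabet $\cA\subset\Qbar$ and an algebraic base $\beta$ with $|\beta|>1$, one therefore tries to deduce the transcendence of $(w)_\beta=\sum_{i\ge0}w_i\beta^{-i}$ from the combinatorics of~$w$. For expansions in integer bases, this was done by Ferenczi and Mauduit~\cite{FM} for Sturmian and ternary Arnoux--Rauzy words, and by Adamczewski and Bugeaud~\cite{AB} for all aperiodic words of linear complexity. General algebraic bases are harder. Sturmian words are treated in \cite{BL,K24}, and $k$-bonacci words in \cite{K24,K26}; see Nguyen~\cite{Ng} for a general criterion.

Seo and Steiner \cite[Theorem~1.3]{SS} recently considered shifts generated by a primitive and recurrent sequence of unimodular substitutions whose Rauzy fractals are compact and form a tiling. They showed that $(w)_\beta$ is transcendental or in $\QQ(\beta,\cA)$ for each word $w$ of such a shift, and that it is transcendental if the shift is dendric. They also asked whether transcendence holds for all Arnoux--Rauzy words \cite[Question~1.1]{SS}. Some of these words are unbalanced and generate weakly mixing shifts~\cite{CFM}.

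Results on algebraic independence usually come from Mahler's method and rely on a functional equation. Masser~\cite{Ma} proved that $\sum_n\lfloor n\theta\rfloor z^n$ takes algebraically independent values at distinct algebraic points with $0<|z|<1$ when $\theta$ is a quadratic irrational. Equivalently, the numbers $(w)_\beta$ are algebraically independent when $w$ is a characteristic Sturmian word of quadratic slope. Adamczewski and Faverjon \cite{AF18,AF26} extended this result and developed a general theory for Mahler functions. A typical dendric word has no self-similarity that would provide such an equation.

In order to treat all choices of digits at once, set
\[
(w)_{\beta,a}:=\sum_{i\ge0:\,w_i=a}\beta^{-i}\qquad(a\in\cA).
\]
Then $(w)_\beta=\sum_a a\,(w)_{\beta,a}$, and we always have
\begin{equation}\label{e:trivial}
\sum_{a\in\cA}(w)_{\beta,a}=\frac{\beta}{\beta-1}.
\end{equation}

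\begin{question}\label{q}
For which dendric words $w$ do the relations \eqref{e:trivial} generate all algebraic relations between the numbers $(w)_{\beta,a}$?
\end{question}

We prove that this is the case for two large classes of words. The terminology is explained in Section~\ref{s:def}.

\begin{theorem}\label{t:main}
Let $X$ be a minimal dendric shift over an alphabet $\cA$ with $d\ge2$ letters. Assume that $X$ is balanced or that $X$ is an Arnoux--Rauzy shift. Then, for each $w\in X$ and $a_0\in\cA$, the numbers
\[
(w)_{\beta,a}\qquad\big(\beta\in\Qbar,\ |\beta|>1,\ a\in\cA\setminus\{a_0\}\big)
\]
are algebraically independent over~$\Qbar$. In particular, if $\cA\subset\Qbar$, then the numbers $(w)_\beta$, $\beta\in\Qbar$, $|\beta|>1$, are algebraically independent.
\end{theorem}

Balance amounts to the compactness of the Rauzy fractals. Compared to the dendric part of \cite[Theorem~1.3]{SS}, we thus remove the tiling property and the conditions on the directive sequence, and we replace transcendence by algebraic independence (see Corollary~\ref{c:sadic}). The bases may be multiplicatively dependent, like $\beta$, $-\beta$ and~$\beta^2$. Theorem~\ref{t:main} also contains the above result of Masser and a positive answer to \cite[Question~1.1]{SS}.

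The theorem does not extend to all dendric shifts, even for a single base (see Proposition~\ref{p:counter}). We do not have a complete answer to Question~\ref{q}, and we do not consider the non-dendric shifts of~\cite{SS}.

Section~\ref{s:def} contains definitions and examples, and reduces Theorem~\ref{t:main} to two statements. For every dendric word, the algebraic relations are described by an algebraic group (Theorem~\ref{t:coset}), and this group is transitive in our two cases (Theorem~\ref{t:trans}). In Section~\ref{s:disj}, we derive two linear disjointness results from the subspace theorem. They are combined with Rauzy graphs in Section~\ref{s:group} to prove Theorem~\ref{t:coset}. Section~\ref{s:crit} gives a topological criterion for transitivity, which is verified for balanced shifts in Section~\ref{s:bal} and for Arnoux--Rauzy shifts in Section~\ref{s:AR}.

\section{Definitions and examples}\label{s:def}
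\subsection{Dendric shifts and balance}
Let $X\subset\cA^\NN$ be a minimal shift in which all $d\ge2$ letters occur. Let $\cL$ be the set of its factors and $\cL_n=\cL\cap\cA^n$. A finite or infinite word is \emph{legal} if its finite factors are in~$\cL$. We write $X^-$ for the compact set of legal left-infinite words, $y^{[n]}$ for the suffix of length $n$ of $y\in X^-$, and $z_{[0,i)}=z_0\cdots z_{i-1}$. The abelianization of a finite word $u$ is $\bl(u)=\sum_i\be_{u_i}\in\ZZ^\cA$. The shift is \emph{balanced} if $\bl(u)-|u|\,\bff$ is bounded on $\cL$ for some $\bff\in\RR^\cA$.

The \emph{extension graph} of $u\in\cL$ is the bipartite graph whose left vertices are the letters $a$ with $au\in\cL$, whose right vertices are the letters $b$ with $ub\in\cL$, and whose edges are the pairs with $aub\in\cL$. The shift is \emph{dendric} if all extension graphs are trees. Equivalently, the return words of each factor form a basis of the free group on~$\cA$; see \cite{Tree,GGLS}.

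Assume that $X$ is dendric, and let $r(u)$ be the number of letters $b$ such that $ub$ is legal. Counting the edges of a tree gives $\sum_{a:\,au\in\cL}(r(au)-1)=r(u)-1$. Hence $\sum_{u\in\cL_n}(r(u)-1)=d-1$ and $|\cL_n|=(d-1)n+1$; in particular, $X$ is aperiodic. Moreover, the number of $u\in\cL_n$ with $r(u)\ge2$ is non-decreasing in~$n$, thus eventually constant. For large~$n$, these factors are therefore the suffixes of finitely many words $y\in X^-$ with $r(y)\ge2$. We call these words \emph{special}. They satisfy
\begin{equation}\label{e:special}
\sum_{y\ \text{special}}(r(y)-1)=d-1.
\end{equation}

\subsection{Weighted abelianizations}
For $x\in(\CC^*)^\cA$ and a finite word $u$, let $x^u=\prod_i x_{u_i}$. For a finite word~$z$, and for an infinite one if all $|x_a|<1$, put
\[
\bc(z;x):=\sum_i x^{z_{[0,i)}}\,\be_{z_i}\in\CC^\cA.
\]
If $z$ is infinite, then $\bc(z;x)$ lies in
\[
Y(x):=\Big\{\bc\in\CC^\cA:\sum_{a\in\cA}(1-x_a)\,c_a=1\Big\}.
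\]
This is an affine space of dimension $d-1$, except that it is empty for $x=\bone$. We identify a scalar $\alpha$ with $\alpha\bone$, so that $\bc(w;1/\beta)=((w)_{\beta,a})_{a\in\cA}$.

\subsection{Examples}
\subsubsection{Shifts with compact Rauzy fractals}
The Rauzy fractal of a primitive sequence of substitutions with frequency vector $\bff$ is the closure of the set of vectors $\bl(u)-|u|\,\bff$, where $u$ runs through the prefixes of the limit words. Every factor occurs in a limit word, so the shift is balanced if this set is bounded.

\begin{corollary}\label{c:sadic}
The conclusion of Theorem~\ref{t:main} holds for each dendric shift generated by a primitive sequence of substitutions with compact Rauzy fractal.
\end{corollary}

Theorem~\ref{t:main} also applies to almost all Cassaigne--Selmer shifts, which are dendric and balanced by~\cite{CLL}.

\subsubsection{Arnoux--Rauzy shifts}\label{s:defAR}
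For $i\in\cA$, define the substitution $\sigma_i$ by $\sigma_i(i)=i$ and $\sigma_i(a)=ai$ for $a\ne i$. Let $i_0^{N_0}i_1^{N_1}\cdots$, with $i_n\ne i_{n+1}$ and $N_n\ge1$, be a directive word containing each letter infinitely often, and set
\[
\tau_n:=\sigma_{i_0}^{N_0}\circ\cdots\circ\sigma_{i_{n-1}}^{N_{n-1}}.
\]
The corresponding \emph{Arnoux--Rauzy shift} consists of the infinite words all of whose factors occur in words $\tau_n(a)$. (The conjugate substitutions $a\mapsto ia$ give the same shift.) It is minimal and dendric~\cite{Tree}.

\subsubsection{An exchange of seven intervals}
The following example rests on a weighted form of the bilinear relations of translation surfaces.

\begin{proposition}\label{p:counter}
There is a word $\tilde w$ in a minimal dendric shift on $7$ letters such that, for each $\beta\in\Qbar$ with $|\beta|>1$, the numbers $(\tilde w)_{\beta,a}$ generate a field of transcendence degree at most~$5$.
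\end{proposition}

\begin{proof}
Let $\theta\in(0,\frac12)$ be irrational. The rotation $u\mapsto\{u+\theta\}$ exchanges $I_1=[0,\frac12)$, $I_2=[\frac12,1-\theta)$ and $I_3=[1-\theta,1)$, and puts them in the order $3\prec1\prec2$. Let $p_n=\{n\theta\}$ and $q_n=1-p_n$. Define $w,w'\in\{1,2,3\}^\NN$ by $w_n=i$ if $p_n\in I_i$, and $w'_n=i$ if $\inf I_i<q_{n+1}\le\sup I_i$. With $[\,\cdot\,]$ denoting truth values, put $F(n,l)=x^{w_{[0,n)}}x^{w'_{[0,l)}}[p_n<q_l]$. Then
\[
F(n,l+1)-F(n+1,l)=x^{w_{[0,n)}}x^{w'_{[0,l)}}\,Q_{w_n,w'_l},\qquad Q_{i,j}:=x_j[i<j]-x_i[i\prec j].
\]
Summing over $n,l\ge0$, we see that $\bc=\bc(w;x)$ and $\bc'=\bc(w';x)$ satisfy
\[
\sum_{i,j}Q_{i,j}\,c_i\,c'_j=\sum_jc'_j-\sum_ic_i.
\]
This equation fails at the point $(\be_1/(1-x_1),\be_3/(1-x_3))$ of $Y(x)^2$. For algebraic~$x$, the pair $(\bc,\bc')$ therefore has transcendence degree at most~$3$.

Let $\phi=1$ on $I_1$ and $\phi=-1$ on $I_2\cup I_3$. Put $\phi_n=\sum_{l<n}\phi(p_l)$, $\zeta=e^{2\pi\mathrm{i}/3}$ and $x(t)=(t,t^{-1},t^{-1})/\beta$, so that $x(t)^{w_{[0,n)}}=t^{\phi_n}\beta^{-n}$. We have $w'_l=1$ if and only if $w_{l+1}\ne1$, and $w'_l=3$ if and only if $w_l=3$. Hence $\bc'=\bc(w';x(\zeta))$ and $\bc''=\bc(w;x(\zeta^{-1}))$ satisfy $c'_1=\zeta\beta(c''_2+c''_3)$ and $c'_3=\zeta^2c''_3$, so that $\bc'$ determines~$\bc''$. The three vectors $\bc(w;x(t))$ with $t^3=1$ thus have transcendence degree at most $2+3$.

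The map
\[
u+i\mapsto\{u+\theta\}+\big((i+\phi(u))\bmod3\big)\qquad(u\in[0,1),\ i\in\{0,1,2\})
\]
of $[0,3)$ is continuous at $1$ and~$2$. It is an exchange of seven intervals, with separation points $i+\frac12$ and $i+1-\theta$. Reduction modulo~$1$ shows that these points have infinite and disjoint orbits. The natural codings thus form a minimal dendric shift~\cite{IET}. Let $\tilde w$ code the orbit $p_n+(\phi_n\bmod3)$ of~$0$. Since $\tilde w_n$ is a function of $(w_n,\phi_n\bmod3)$, each $(\tilde w)_{\beta,a}$ is a $\QQ(\zeta)$-linear combination of the coordinates of our three vectors.
\end{proof}

\subsection{The frame of a dendric word}\label{s:frame}
From now on, we fix a minimal dendric shift~$X$, a word $w\in X$, a letter~$a_0$, and distinct algebraic numbers $\beta_1,\dots,\beta_m$ with $|\beta_j|>1$. Let $\alpha_j=1/\beta_j$ and $K=\QQ(\beta_1,\dots,\beta_m)$, and let $\Gamma\subset K^*$ be the group generated by $-1,\alpha_1,\dots,\alpha_m$.

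A \emph{frame} at $(x_1,\dots,x_m)$, with $x_j\in(\CC^*)^\cA\setminus\{\bone\}$, is a tuple of affine bijections $\CC^{d-1}\to Y(x_j)$. It is given by an origin and $d-1$ basis vectors for each~$j$. The group $G=\mathrm{Aff}(\CC^{d-1})^m$ acts simply transitively on frames from the right. If $x_{j,a_0}\ne1$ for all~$j$, then the coordinates $c_a$, $a\ne a_0$, define the \emph{standard frame}, which we use to identify frames with elements of~$G$.

For each special word $y$ and each letter $a$ such that $ya$ is legal, choose $z^{y,a}\in X$ starting with $a$ such that $yz^{y,a}$ is legal. Let $a_y$ be one of these letters.

\begin{definition}[Frame of $w$]
The frame $\Psi\in G(\CC)$ of $w$ is the frame at $(\alpha_1,\dots,\alpha_m)$ with origins $\bc(w;\alpha_j)$ and basis vectors
\begin{equation}\label{e:vectors}
\bc(z^{y,a};\alpha_j)-\bc(z^{y,a_y};\alpha_j)\qquad(y\ \text{special},\ a\ne a_y).
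\end{equation}
We denote by $V$ the smallest closed subvariety of $G$ defined over $K$ that contains~$\Psi$.
\end{definition}

There are $d-1$ vectors \eqref{e:vectors} by \eqref{e:special}. Lemma~\ref{l:frame} shows that they are linearly independent.

\begin{theorem}\label{t:coset}
For every minimal dendric shift, we have $V=\Psi H$ for an algebraic subgroup $H\subset G$ defined over~$K$.
\end{theorem}

\begin{theorem}\label{t:trans}
If $X$ is balanced or an Arnoux--Rauzy shift, then $H$ acts transitively on $(\CC^{d-1})^m$, for a suitable choice of the words $z^{y,a}$.
\end{theorem}

These results imply Theorem~\ref{t:main}. Indeed, a polynomial over $K$ that vanishes at $\Psi(0)=((w)_{\beta_j,a})_{j,\,a\ne a_0}$ vanishes at $g(0)$ for all $g\in V=\Psi H$, hence everywhere. The group $H$ plays the role of the difference Galois group in Mahler's method.

\section{Linear disjointness}\label{s:disj}
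\subsection{The subspace theorem along an ultrafilter}
Let $D=[K:\QQ]$. We normalize the absolute values $|\cdot|_\nu$ of $K$ so that $h(\bz)=\sum_\nu\log|\bz|_\nu$, with $|\bz|_\nu=\max_i|z_i|_\nu$, is the absolute logarithmic height. The height of a number $b$ is $h(1,b)$. Let $S$ consist of the Archimedean places and of those with $|\alpha_j|_\nu\ne1$ for some~$j$. We use the following form of the subspace theorem; see \cite[Theorem~7.2.2]{BG}.

\begin{proposition}\label{p:subspace}
For $\nu\in S$, let $\ell_{\nu,1},\dots,\ell_{\nu,M}$ be independent linear forms on~$K^M$, and let $\varepsilon>0$. Then all $\bz\in K^M$ outside finitely many proper subspaces satisfy
\[
\sum_{\nu\in S}\sum_{i=1}^M\log|\ell_{\nu,i}(\bz)|_\nu+M\sum_{\nu\notin S}\log|\bz|_\nu\ge-\varepsilon\,h(\bz).
\]
\end{proposition}

Let $\omega$ be a non-principal ultrafilter on~$\NN$. A statement holds for \emph{most}~$n$ if it holds on a set in~$\omega$. We take limits along~$\omega$ and identify sequences that agree for most~$n$. In particular, a sequence with finitely many values is constant. If a statement holds for most $n$ for every~$\omega$, then it holds for all large~$n$.

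A \emph{scale} is a sequence of positive numbers with $\lim L_n=\infty$. Given a scale, a complex sequence $c$ and a tuple $b$ of sequences in~$K$, put
\[
v(c):=-\lim\frac{\log|c_n|}{L_n},\qquad\Ht(b):=\lim\frac{h(1,b_n)}{L_n}.
\]
The sequences with $v>-\infty$, modulo those with $v=\infty$, form a field $\Omega\supset\CC$ with valuation~$v$ (Robinson's field of asymptotic numbers). The sequences $b$ in $K$ with $\Ht(b)<\infty$ form a field~$\cK$. It embeds in $\Omega$ because $|v(b)|\le D\Ht(b)$ for $b\ne0$, by Liouville's inequality.

A \emph{unit} is a sequence in~$\Gamma$. Two units are \emph{proportional} if their quotient is constant. A homogeneous linear equation has, up to scaling, only finitely many solutions in $\Gamma$ without vanishing subsums \cite[Section~7.4]{BG}. Hence
\begin{equation}\label{e:unit}
\text{pairwise non-proportional units are linearly independent over $K$.}
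\end{equation}
Let $\cU\subset\cK^*$ be a group of units, $k=K(\cU)$, and let $\hat k$ be the closure of $k$ in~$\Omega$. We write elements of $K[\cU]$ as linear combinations of pairwise non-proportional units with non-zero coefficients, and call these units their \emph{monomials}.

\subsection{Sequences of finite height}
In the next proof, we multiply one linear form by many monomials and select coordinates with monomial orders. This device comes from the work of Corvaja and Zannier~\cite{CZ} and Levin~\cite{Le} on greatest common divisors.

\begin{lemma}\label{l:key}
Let $b=(b_1,\dots,b_r)\in\cK^r$.
\begin{enumerate}[\upshape(i)]
\item If the $b_i$ are linearly independent over $k$, $\phi\in K[\cU]^r\setminus\{0\}$, and $\mu$ is the least valuation of a monomial of~$\phi$, then $v(\sum_i\phi_ib_i)\le\mu+2rD\Ht(b)$.
\item If the $b_i$ span a space of dimension $r-1$ over $k$, then $\sum_i\phi_ib_i=0$ for some $\phi\in K[\cU]^r\setminus\{0\}$ all of whose monomials $u$ satisfy $\Ht(u)\le2r\Ht(b)$.
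\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), we can assume that $r\ge2$, and we start with any relation $\phi\ne0$. The group $\cU$ is torsion-free modulo constants. Hence $\phi\in K[\Lambda]^r$ for a free abelian group $\Lambda\subset\cU$ of finite rank that contains no constant other than~$1$. By \eqref{e:unit}, $K[\Lambda]$ is a ring of Laurent polynomials. In (ii), we can thus assume that the $\phi_i$ are coprime and that $1$ is one of their monomials.

Let $B$ be a box in $\Lambda$, and let $B'$ be the set of $\gamma\in\Lambda$ such that all monomials of $\gamma\phi$ lie in~$B$. We choose $B$ so large that $|B'|\ge|B|/2$. Consider the point $\bz=(\gamma b_i)_{\gamma\in B,\,1\le i\le r}$. For $\gamma\in B'$, the coefficients of $\gamma\phi$ define a linear form $\ell_\gamma$ over $K$, and $\ell_\gamma(\bz)=\gamma\Phi$ with $\Phi=\sum_i\phi_ib_i$.

For $\nu\in S$, put $\lambda_\nu(c)=\lim\log|c_n|_\nu/L_n$. Choose a $\Lambda$-invariant total order on $\Lambda\times\{1,\dots,r\}$ that refines~$\lambda_\nu$, and let $(\gamma_\nu,i_\nu)$ be the largest term of~$\phi$. Let $\mathcal B_\nu$ be the set of coordinate forms with index outside $B'\gamma_\nu\times\{i_\nu\}$. By triangularity, $\mathcal B_\nu\cup\{\ell_\gamma:\gamma\in B'\}$ is a basis of the space of linear forms. Note that $\sum_{\nu\in S}\lambda_\nu(\gamma)=0$ for $\gamma\in\Lambda$, and that $|\bz|_\nu=|b|_\nu$ for $\nu\notin S$.

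(i) The coordinates of $\bz$ are linearly independent over~$K$, so $\bz$ avoids any given proper subspace for most~$n$. We apply Proposition~\ref{p:subspace} with the above basis at the place $\nu_0$ given by $K\subset\CC$, and with the coordinate forms at the other places. Dividing by $L_n$ and letting $\varepsilon\to0$, we get
\[
0\le r|B|\Ht(b)+|B'|\big(\lambda_{\nu_0}(\Phi)-\lambda_{\nu_0}(\gamma_{\nu_0})\big).
\]
Since $\lambda_{\nu_0}$ equals $-v/D$ or $-2v/D$, and $v(\gamma_{\nu_0})=\mu$, this proves~(i).

(ii) Each relation over $K[\Lambda]$ is of the form $\psi\phi$ with $\psi\in K[\Lambda]$. If its monomials lie in~$B$, then those of $\psi$ lie in~$B'$, as one sees from the extreme degrees in each variable. Therefore $\bz$ lies in $\bigcap_{\gamma\in B'}\ker\ell_\gamma$ and in no smaller subspace defined over~$K$. We apply Proposition~\ref{p:subspace} in this space, with the forms $\mathcal B_\nu$ at each $\nu\in S$. This gives
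\[
0\le r|B|\Ht(b)-|B'|\sum_{\nu\in S}\lambda_\nu(\gamma_\nu).
\]
As $1$ is a monomial of $\phi$, the last sum is at least $\Ht(u)$ for each monomial $u$ of~$\phi$.
\end{proof}

The case $r=1$, $b_1=1$ of (i) shows that
\begin{equation}\label{e:gauss}
v(\phi)\ \text{is the least valuation of a monomial of}\ \phi\qquad(\phi\in K[\cU]\setminus\{0\}).
\end{equation}

\begin{proposition}\label{p:disj1}
The fields $\cK$ and $\hat k$ are linearly disjoint over~$k$.
\end{proposition}

\begin{proof}
Let $b_1,\dots,b_r\in\cK$ be linearly independent over~$k$. By Lemma~\ref{l:key}~(i) and \eqref{e:gauss}, we have $v(\sum_i\phi_ib_i)\le\min_iv(\phi_i)+2rD\Ht(b)$ for $\phi_i\in K[\cU]$. This inequality extends to $k$ by clearing denominators, and to $\hat k$ by continuity.
\end{proof}

\subsection{Sparse numbers}
\begin{definition}[Sparse number]\label{d:sparse}
A number $c\in\CC$ is \emph{sparse} if there is an integer $C$ with the following property. For each $T>0$, there is $C_T$ such that, for all large~$n$,
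\[
\Big|c-\sum_{l=1}^C\phi_lb_l\Big|\le e^{-Tn}
\]
for some $b_l\in K$ of height at most $Cn$ and some sums $\phi_l$ of at most $C_T$ elements of $\Gamma$ of height at most~$C_Tn$.
\end{definition}

Sparse numbers form a $K$-algebra. It is essential that $C$ does not depend on~$T$.

\begin{proposition}\label{p:disj2}
The algebra of sparse numbers and $\hat k$ are linearly disjoint over~$K$.
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{e:claim}
v(c_1u_1+\dots+c_qu_q)=\min_iv(u_i)
\end{equation}
for non-zero sparse numbers $c_i$ and pairwise non-proportional units $u_i\in\cK$. For $K$-linearly independent sparse numbers~$c_i$, the claim gives $v(\sum_ic_i\phi_i)=\min_iv(\phi_i)$ for $\phi_i\in K[\cU]$. This extends to $\phi_i\in\hat k$ as above, and proves the proposition.

We prove \eqref{e:claim} by induction on~$q$, for all scales at once, taking for $\cU$ the group of all units in~$\cK$. The case $q=1$ and the inequality $\ge$ are clear. Let $q\ge2$, and assume w.l.o.g.\ that $u_1=1$. The heights $h(u_{1,n},\dots,u_{q,n})$ are $O(L_n)$ and form a scale, by Northcott's theorem. The claim for this scale implies the claim for~$(L_n)$, so we can assume that $\Ht(u_1,\dots,u_q)=1$. Then the equivalence relation $\Ht(u_i/u_{i'})=0$ has at least two classes. For each class~$I$, let $u_I$ be one of its units. By induction, $v(\sum_{i\in I}c_iu_i)=v(u_I)$.

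Let $T,\delta>0$. Implied constants below are independent of~$\delta$, and depend on $T$ only when indicated. Definition~\ref{d:sparse}, applied with $\lceil\delta L_n\rceil$ in place of~$n$, gives $O(1)$ elements $b_l\in\cK$ with $\Ht(b_l)=O(\delta)$ and approximations $c'_i$ with $v(c_i-c'_i)\ge T\delta$. Each $c'_i$ is a $K[\cU]$-linear combination of the $b_l$ whose monomials have $\Ht=O_T(\delta)$. The sums $s_I=\sum_{i\in I}c'_iu_i$ still satisfy $v(s_I)=v(u_I)$.

Let $b_1,\dots,b_r$ be a basis of the $k$-span of the~$b_l$. By Lemma~\ref{l:key}~(ii), there is a non-zero $\psi\in K[\cU]$ such that each $\psi b_l$ is a $K[\cU]$-linear combination of $b_1,\dots,b_r$, and the monomials of $\psi$ and of all coefficients have $\Ht=O(\delta)$. Thus
\[
\psi s_I=\sum_{l=1}^r\phi_{I,l}\,b_l,
\]
where each monomial $u$ of $\phi_{I,l}\in K[\cU]$ satisfies $\Ht(u/u_I)=O_T(\delta)$. We have $v(\psi)=O(\delta)$ by \eqref{e:gauss}, hence $\min_lv(\phi_{I,l})\le v(u_I)+O(\delta)$. If $\delta$ is small in terms of $T$ and the~$u_i$, then monomials coming from different classes are not proportional, so they do not cancel in $\sum_I\phi_{I,l}$. Lemma~\ref{l:key}~(i) now gives
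\[
v\Big(\sum_ic'_iu_i\Big)\le\min_iv(u_i)+C'\delta,
\]
with $C'$ independent of $T$ and~$\delta$. Taking $T>C'$, we can replace $c'_i$ by $c_i$ in this inequality. Letting $\delta\to0$ proves \eqref{e:claim}.
\end{proof}

\section{The group of a dendric word}\label{s:group}
\subsection{Chains on Rauzy graphs}
The Rauzy graph $\cG_n$ has vertex set $\cL_n$ and edge set~$\cL_{n+1}$. An edge $e$ goes from its prefix $u$ to its suffix $u'$ and is labelled by its last letter~$b$. A \emph{chain} is a linear combination $\bc=\sum_ec_e[e]$ of edges. For $x\in(\CC^*)^\cA$, we define the boundary by $\partial_x[e]=[u]-x_b[u']$. The chains of $\cG_0$ whose boundary is the unique vertex form the space~$Y(x)$. Deleting first letters gives projections $\cG_{n+1}\to\cG_n$ that commute with~$\partial_x$.

If $u\in\cL_n$ and $uz$ is legal, then $z$ labels a path $e_0e_1\cdots$ starting at~$u$. We set $\bc_n(u,z;x)=\sum_ix^{z_{[0,i)}}[e_i]$. This chain projects to $\bc(z;x)$ in $\cG_0$, and its boundary is $[u]$ if $z$ is infinite.

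\begin{lemma}\label{l:frame}
For all $x$ and~$n$, the projection $\cG_n\to\cG_0$ is injective on $\ker\partial_x$. For each~$j$, the vectors \eqref{e:vectors} are linearly independent.
\end{lemma}

\begin{proof}
Let $\bc$ be a chain of $\cG_{n+1}$ with zero boundary and zero projection to~$\cG_n$. The second condition means that $\sum_ac_{aub}=0$ for all $u\in\cL_n$, $b\in\cA$. The first one then gives $\sum_bc_{aub}=0$ for all $a$ and~$u$. Thus $(c_{aub})_{a,b}$ are weights on the edges of a tree whose sum at each vertex is zero. Removing leaves one by one, we obtain $\bc=0$. This proves the first statement.

A linear relation between the vectors \eqref{e:vectors} has the form $\sum t_{y,a}\bc(z^{y,a};\alpha_j)=0$, with $\sum_at_{y,a}=0$ for each~$y$. By the first statement, $\sum t_{y,a}\bc_n(y^{[n]},z^{y,a};\alpha_j)=0$ for all~$n$. In other words, the complex measure
\[
\sum_{y,a}t_{y,a}\sum_{i\ge0}\alpha_j^i\,\delta_{y\,z^{y,a}_{[0,i+1)}}
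\]
on $X^-$ vanishes on all cylinders, hence is zero. Write $y'<y$ if $y=y'u$ for a non-empty word~$u$. By aperiodicity, this is a strict partial order. If $y$ is minimal among the words with some $t_{y,a}\ne0$, then the measure has mass $t_{y,a}$ at~$ya$, a contradiction.
\end{proof}

Choose $y_0\in X^-$ such that $y_0w$ is legal, and let $\cY$ consist of $y_0$ and the special words. Let $n$ be large. The vertices $y^{[n]}$, $y\in\cY$, are then distinct. We call them \emph{marked} and identify them with the elements of~$\cY$. All other vertices have a single outgoing edge. The set $E_n$ of edges leaving marked vertices has $|\cY|+d-1$ elements. A \emph{link} of order $n$ is a triple $(y,u,y')$ with $y,y'\in\cY$ such that $y^{[n]}u$ is legal and ends with~$(y')^{[n]}$.

Starting with $e\in E_n$, follow the unique path up to the next marked vertex. It exists by minimality and defines a link $(o(e),p_e,t(e))$. Its edges have distinct initial vertices, so $|p_e|\le dn$. Each chain whose boundary is supported on marked vertices satisfies
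\begin{equation}\label{e:decomp}
\bc=\sum_{e\in E_n}c_e\,\bc_n(o(e),p_e;x).
\end{equation}
Indeed, the difference of the two sides is supported on the edges leaving unmarked vertices, and these edges form no directed cycle. If it were non-zero, its boundary would not vanish at a source of its support, which is an unmarked vertex.

For later use, we rescale the coordinates by $c_e=\chi_{o(e)}\tilde c_e$, with non-zero numbers $\chi_y$ and $\chi_{y_0}=1$. By \eqref{e:decomp}, the chains with boundary $[y_0]$ correspond to the solutions of
\begin{equation}\label{e:system}
\sum_{e:\,o(e)=y}\tilde c_e-\sum_{e:\,t(e)=y}\frac{\chi_{o(e)}\,x^{p_e}}{\chi_y}\,\tilde c_e=\delta_{y,y_0}\qquad(y\in\cY).
\end{equation}
For $x=\alpha_j$ and $\chi=1$, the homogeneous system has at most $d-1$ independent solutions by Lemma~\ref{l:frame}, so its rank is~$|\cY|$. For each $n$ and~$j$, we fix a maximal minor that does not vanish at this point. Whenever this minor is non-zero at $(x,\chi)$, the remaining $d-1$ unknowns parametrize the solutions of \eqref{e:system}. By Lemma~\ref{l:frame}, projection to $\cG_0$ then gives an affine bijection
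\[
A_{n,j}(x,\chi):\CC^{d-1}\to Y(x).
\]
Set $A_n=(A_{n,j}(\alpha_j,1))_j\in G(K)$.

\begin{lemma}\label{l:An}
The entries of $A_n$ have height $O(n)$, and the entries of $\Psi$ are sparse. If $L_n=n$ and $\cU$ contains all sequences $\alpha_j^{|u_n|}$, where $u_n$ is the word of a link of order $n$ and $|u_n|=O(n)$, then $(A_n^{-1}\Psi)_n\in G(\hat k)$.
\end{lemma}

\begin{proof}
By Cramer's rule and \eqref{e:decomp}, the entries of $A_n$ are quotients of polynomials in $\alpha_j$ of degree $O(n)$ with integer coefficients of size~$O(n)$. This gives the height bound.

Let $y\in\cY$ and $z\in X$ be such that $yz$ is legal, and let $e\in E_n$. The coefficient $c_e$ of $\bc_n(y^{[n]},z;\alpha_j)$ is the sum of $\alpha_j^i$ over the positions $i$ at which the word $e$ occurs in~$y^{[n]}z$. Let $p\le n+1$ be the least period of~$e$. By the theorem of Fine and Wilf, two consecutive occurrences at distance at most $n/2$ are at distance~$p$. The occurrences with $i\le Tn$ therefore form at most $2T+1$ arithmetic progressions $i,i+p,\dots,i'$. Summing over these progressions, we get
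\begin{equation}\label{e:ce}
c_e=\sum\frac{\alpha_j^i-\alpha_j^{i'+p}}{1-\alpha_j^p}+O(|\alpha_j|^{Tn}).
\end{equation}
By \eqref{e:decomp}, we have $\bc(z;\alpha_j)=\sum_{e\in E_n}c_e\,\bc(p_e;\alpha_j)$. Hence the coordinates of $\bc(z;\alpha_j)$ are sparse, with the coordinates of the vectors $\bc(p_e;\alpha_j)/(1-\alpha_j^p)$ as numbers~$b_l$.

The entries of $A_n^{-1}\Psi$ are coefficients $c_e$ as above or differences of two of them. In \eqref{e:ce}, $i$ and $i'$ are lengths of links. So is $p$ if $i<i'$, and the summand is $\alpha_j^i$ if $i=i'$. As $T$ is arbitrary, $c_e\in\hat k$.
\end{proof}

\subsection{The Zariski closure of the frame}
We regard $G$ as an open subset of the affine space of tuples $Z$ of affine maps. Right multiplications are affine automorphisms of this space, so they preserve degrees.

\begin{proof}[Proof of Theorem~\ref{t:coset}]
Let $I\subset K[Z]$ be the ideal of polynomials vanishing at~$\Psi$. Consider first any $\omega$, scale and group~$\cU$, and any $A\in G(\cK)$ such that $\Psi'=A^{-1}\Psi\in G(\hat k)$. Let $I'\subset k[Z]$ be the ideal of polynomials vanishing at~$A$. By Proposition~\ref{p:disj2} and Lemma~\ref{l:An}, $I$ generates the ideal of $\Psi$ in $\hat k[Z]$. By Proposition~\ref{p:disj1}, $I'$ generates the ideal of $A$ in $\hat k[Z]$. Since $\Psi=A\Psi'$, we obtain that
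\begin{equation}\label{e:ideals}
I'\,\Omega[Z]=\{Q(Z\Psi'):Q\in I\,\Omega[Z]\}.
\end{equation}

Let $I$ be generated in degree at most~$e$. Let $\mathcal J$ be the complex vector space of polynomials $Q(Z\Psi)$ with $Q\in I\,\CC[Z]$ and $\deg Q\le e$. Its zero set in $G$ is $H':=V\Psi^{-1}$. We show that $\mathcal J$ is defined over~$K$.

Take $L_n=n$, let $\cU$ be the group of all units in~$\cK$, and $A=(A_n)$; this is allowed by Lemma~\ref{l:An}. Among the products of at most $e$ entries of~$A$, choose a basis of their $k$-span. Apply Lemma~\ref{l:key}~(ii) to this basis together with each of the other products. This yields a basis of the part of degree at most $e$ of~$I'$, whose coefficients have $\Ht$ bounded independently of~$\omega$. By \eqref{e:ideals}, the substitution $Z\mapsto ZA$ turns it into a basis of $\mathcal J\otimes\Omega$. Hence each ratio $\theta\in\CC$ of Pl\"ucker coordinates of $\mathcal J$ is equal in $\Omega$ to some $b\in\cK$ with $\Ht(b)<C$, where $C$ does not depend on~$\omega$.

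Fix $T>2CD$. Since $\omega$ is arbitrary, there is for all large $n$ some $b_n\in K$ of height at most $Cn$ with $|\theta-b_n|\le e^{-Tn}$. Liouville's inequality gives $b_n=b_{n+1}$ for large~$n$, thus $\theta\in K$.

Therefore $H'$ is defined over~$K$. The closed set $\{g\in G:H'g\subset V\}$ is then defined over $K$ and contains~$\Psi$, so it contains~$V$. This means that $H'H'\subset H'$. A non-empty closed subsemigroup of an algebraic group is a subgroup. Hence $V=\Psi H$, where $H=\Psi^{-1}H'\Psi=\{g:Vg\subset V\}$ is defined over~$K$.
\end{proof}

\begin{corollary}\label{c:rational}
For any $\omega$, scale and group $\cU$, if $A\in G(\cK)$ and $A^{-1}\Psi\in G(\hat k)$, then the coset $A^{-1}V$ is a $k$-rational point of~$G/H$.
\end{corollary}

\begin{proof}
By \eqref{e:ideals}, the variety $V(\Psi')^{-1}=H'A$ is defined over~$k$. Hence so is $\{g:H'Ag\subset V\}=A^{-1}V$.
\end{proof}

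\section{A criterion for transitivity}\label{s:crit}
We now let the weights of the letters vary independently. Identify $\Gamma$ modulo torsion with~$\ZZ^\rho$, and let $\bk_j\in\ZZ^\rho$ be the image of~$\alpha_j$. As $|\alpha_j|<1$, the $\bk_j$ lie in an open half-space. Let $\bT$ be the torus of points $s=(s_a)_{a\in\cA}$ with $s_a\in(\CC^*)^\rho$. Its characters are written $s^\bN$, with matrices $\bN\in\ZZ^{\rho\times\cA}$. Fix an integer $q\ge1$ and put
\[
x_j(s):=(\alpha_j\,s_a^{q\bk_j})_{a\in\cA},\qquad\Sigma_j:=\{s\in\bT:x_j(s)=\bone\}.
\]
Each $x_j$ is a surjective submersion onto $(\CC^*)^\cA$, so $\Sigma_j$ has pure codimension~$d$. The frames at $(x_1(s),\dots,x_m(s))$ form a principal $G$-bundle $\cP$ over $\bT\setminus\bigcup_j\Sigma_j$, and $V$ is a point of the fibre of $\cP/H$ over $s=1$.

\subsection{A topological obstruction}
\begin{proposition}\label{p:top}
Let $\pi:\bT'\to\bT$ be a surjective smooth morphism of varieties. Assume that the pullback of $\cP/H$ has a holomorphic section outside a closed subvariety $B\supset\pi^{-1}(\bigcup_j\Sigma_j)$ of codimension at least~$d$. Then $H$ acts transitively on $(\CC^{d-1})^m$.
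\end{proposition}

\begin{proof}
We show by induction on $|J|$ that $H$ is transitive on $(\CC^{d-1})^J$ for each $J\subset\{1,\dots,m\}$. Let $J\ne\emptyset$, choose $j\in J$ with $\|\bk_j\|$ maximal, and put $J'=J\setminus\{j\}$.

Write $q\bk_j=p\bk$ with $\bk$ primitive and $p\ge1$. The components of $\Sigma_j$ are given by equations $s_a^{\bk}=\zeta_a$, $a\in\cA$, where $\zeta_a^p=\beta_j$. Choose a component for which some $\zeta_a/\zeta_b$ is a primitive $p$-th root of unity. If it lies in $\Sigma_{j'}$ with $j'\in J$, then $q\bk_{j'}=p'\bk$ with $0<p'\le p$, and $\zeta_a^{p'}=\zeta_b^{p'}=\beta_{j'}$. This forces $p'=p$ and $j'=j$.

Let $s_0\in\bT'$ be a general point above this component. Then $x_{j'}(\pi s_0)\ne\bone$ for $j'\in J'$, and $B$ coincides with $\pi^{-1}(\Sigma_j)$ near~$s_0$. Let $\Delta$ be a small $d$-dimensional complex ball centred at $s_0$ and transversal to~$B$. On $\Delta^*=\Delta\setminus\{s_0\}$, we have a section $s\mapsto g(s)H$, where the frame $g(s)$ can be chosen holomorphic locally. We also choose points $\eta(s)\in\prod_{j'\in J'}Y(x_{j'}(\pi s))$ that depend holomorphically on $s$ in the whole ball~$\Delta$.

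Let $O$ be a closed orbit of $H$ in $(\CC^{d-1})^J$. As $H$ is transitive on $(\CC^{d-1})^{J'}$, the fibre $O_0\subset\CC^{d-1}$ of $O$ over $0\in(\CC^{d-1})^{J'}$ is a non-empty smooth closed subvariety, of pure dimension~$e$, say. Consider
\[
W:=\{(s,\bc)\in\Delta^*\times\CC^\cA:(\bc,\eta(s))\in g(s)O\}.
\]
Multiplying $g(s)$ by a holomorphic function with values in~$H$, we can locally arrange that $g(s)$ maps $0\in(\CC^{d-1})^{J'}$ to~$\eta(s)$. Therefore $W\to\Delta^*$ is a holomorphic fibre bundle with fibre~$O_0$. Moreover, $W$ is closed in the hypersurface $\{(s,\bc):\bc\in Y(x_j(\pi s))\}$ of $\Delta\times\CC^\cA$, because this hypersurface has no point above~$s_0$. Thus $W$ is a Stein manifold of dimension $d+e$. By the theorem of Andreotti and Frankel~\cite{AnF}, its rational cohomology vanishes in degrees larger than $d+e$.

The base $\Delta^*$ is homotopy equivalent to the simply connected sphere of dimension $2d-1$. Let $l\ge0$ be the top degree in which $O_0$ has non-zero rational cohomology. In the Leray--Serre spectral sequence, the non-zero term $E_2^{2d-1,l}$ is neither the source nor the target of a non-zero differential. Hence $2d-1+l\le d+e$, which gives $e\ge d-1$. We conclude that $O_0=\CC^{d-1}$ and $O=(\CC^{d-1})^J$.
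\end{proof}

\subsection{Construction of a section}
Fix an equivariant embedding of $G/H$ into a projective space, defined over~$K$. Corollary~\ref{c:rational} describes $V$ by a rational formula at each scale. The next proposition glues these formulas.

\begin{proposition}\label{p:glue}
For large~$n$, let $A_n(s)$ be a rational section of $\cP$ over~$K$, and let $\cM_n$ be a set of functions $\gamma s^\bN$ with $\gamma\in\Gamma$. Given~$\omega$, let $R$ and $R'$ be the $K$-algebras generated by the sequences $(f_n^{\pm1})$ with $f_n\in\cM_n$ and with $f_n\in\cM_n\cup\cM_{n+1}$, respectively. Assume the following for every~$\omega$.
\begin{enumerate}[\upshape(a)]
\item If $\gamma_ns^{\bN_n}$ is a product of generators of $R'$ and $\gamma_n$ is constant, then $\bN_n=0$.
\item If $\gamma_ns^{\bN_n}$ is a product of generators of $R$ and $\bN_n\ne0$, then some row of $\bN_n$ lies in no fixed hyperplane of~$\QQ^\cA$.
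\item There is $P\in R\setminus\{0\}$ such that $A_n(s)$ is regular wherever $P_n(s)\ne0$. The entries of $A_n(s)^{-1}A_{n+1}(s)$ are quotients of elements of~$R'$.
\item The point $A_n(1)^{-1}V\in G/H$ has homogeneous coordinates that are the values at $s=1$ of elements of~$R$.
\end{enumerate}
Then $\cP/H$ has a rational section $\xi$ that is regular outside a subvariety of $\bT$ of codimension at least~$d$. For most~$n$, the elements of $R$ in {\upshape(d)} are homogeneous coordinates of $A_n(s)^{-1}\xi(s)$.
\end{proposition}

\begin{proof}
By (a) and \eqref{e:unit}, evaluation at $s=1$ is injective on~$R'$. For each~$\omega$, condition (d) gives a formula for $A_n(1)^{-1}V$ that is valid on a set in~$\omega$. By compactness of the space of non-principal ultrafilters, finitely many of these sets cover all large~$n$. For each large~$n$, choose one of these finitely many formulas that is valid. Without setting $s=1$, it defines a point $\eta_n(s)$ of the projective space over~$K(s)$.

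For any $\omega$, the coordinates of $(\eta_n)$ lie in $R$ and those of $(\eta_{n+1})$ lie in~$R'$. The equations stating that $\eta_n$ is in the closure of $G/H$ and that $\eta_n=A_n^{-1}A_{n+1}\eta_{n+1}$ hold at $s=1$. By (c) and injectivity, they hold identically in $s$ for most~$n$. As $\omega$ is arbitrary, they hold for all large~$n$. Since $\eta_n(1)\in G/H$, we obtain a rational section $\xi=A_n\eta_n$ of $\cP/H$ that is independent of~$n$. The last assertion of the proposition also follows from injectivity.

Let $B\subset\bT$ be the complement of the domain of~$\xi$, and fix~$\omega$. Choose a non-constant homogeneous polynomial $F$ over $K$ that vanishes on the boundary of $G/H$ and does not vanish at $\eta_n(1)$ for most~$n$. Then $P'=(P_nF(\eta_n))_n$ is a non-zero element of~$R$, and $P'_n$ vanishes on~$B$. By the theorem of Bieri and Groves~\cite{BiG}, there is a rational polyhedral cone of dimension $\dim B$ consisting of weight vectors for which no Laurent polynomial vanishing on $B$ has a single monomial of lowest weight. This cone is covered by the hyperplanes orthogonal to the differences of distinct exponents of~$P'_n$. It is thus orthogonal to one such difference~$\bN_n$. Hence $\bN_n$ lies in a fixed rational subspace of dimension $\operatorname{codim}B$. By~(b), this subspace projects onto~$\QQ^\cA$, so $\operatorname{codim}B\ge d$.
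\end{proof}

\section{Transitivity for balanced shifts}\label{s:bal}
In this section, we prove the first case of Theorem~\ref{t:trans}.

\begin{proposition}\label{p:bal}
If $X$ is balanced, then $H$ is transitive.
\end{proposition}

\begin{proof}
Let $E=\RR^\cA/\RR\bff$. Deleting the last letter is a minimal map of~$X^-$. By the Gottschalk--Hedlund theorem \cite[Theorem~2.9.4]{KH}, a continuous function with bounded Birkhoff sums for such a map is a continuous coboundary. Hence there is a continuous map $g:X^-\to E$ with $g(yu)=g(y)+\bl(u)$ and $g(y_0)=0$. By uniform continuity, the links $(y,u,y')$ of order $n$ satisfy
\begin{equation}\label{e:link}
\bl(u)=g(y')-g(y)+o(1)\quad\text{in}\ E,
\end{equation}
uniformly as $n\to\infty$. In the same way, $\bl(u)$ is close to $0$ in $E$ for all return words $u$ of a long factor. An integer linear form vanishing at $\bff$ thus vanishes at these vectors, which generate $\ZZ^\cA$ by dendricity. So $\bff$ has rationally independent coordinates (see also~\cite{Dim}).

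In particular, $\QQ^\cA$ embeds in~$E$. Choose a $\QQ$-linear retraction $\kappa:E\to\QQ^\cA$, and let $q$ be a common denominator of the vectors $\kappa(g(y))$, $y\in\cY$. Put
\[
\chi_{j,y}(s):=s^{q\bk_j\otimes\kappa(g(y))},\qquad A_n(s):=\big(A_{n,j}(x_j(s),\chi_j(s))\big)_j.
\]
Let $\cM_n$ be the set of functions
\[
\frac{\chi_{j,y}(s)\,x_j(s)^u}{\chi_{j,y'}(s)}=\alpha_j^{|u|}\,s^{q\bk_j\otimes(\bl(u)-\kappa(g(y')-g(y)))},
\]
where $1\le j\le m$ and $(y,u,y')$ is a link of order~$n$. Then $\cM_{n+1}\subset\cM_n$, so $R'=R$. By Proposition~\ref{p:top}, it suffices to check the conditions of Proposition~\ref{p:glue}.

Let $\gamma_ns^{\bN_n}$ be a product of generators. By \eqref{e:link}, each row of $\bN_n$ is of the form $q(\bv_n-\kappa(\theta))$, where $\bv_n\in\ZZ^\cA$ converges in $E$ to~$\theta$. The corresponding coordinate of the image of $\gamma_n$ in $\ZZ^\rho$ is $\langle\bv_n,\bone\rangle$, and we have $\bv_n=\langle\bv_n,\bone\rangle\,\bff+O(1)$. If $\langle\bv_n,\bone\rangle$ is bounded, then $\bv_n$ is constant, so $\kappa(\theta)=\bv_n$ and the row is zero. Otherwise, the direction of the row tends to that of~$\pm\bff$, which is in no rational hyperplane. This proves (a) and~(b).

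The coefficients of \eqref{e:system} lie in~$R$, so we can take for $P$ the product of the chosen minors. To compute $A_n^{-1}A_{n+1}$, we solve \eqref{e:system} at order $n+1$ by Cramer's rule and project the resulting chain to~$\cG_n$. By \eqref{e:decomp}, the projection is given by
\[
\tilde c_e=\sum_{e'\in E_{n+1}}\tilde c_{e'}\sum_u\frac{\chi_{o(e')}\,x^u}{\chi_{o(e)}}\qquad(e\in E_n),
\]
where $u$ runs through the proper prefixes of $p_{e'}$ after which the projected path takes the edge~$e$. There are at most $d$ such prefixes, since at most $d$ vertices of $\cG_{n+1}$ project to~$o(e)$. Each triple $(o(e'),u,o(e))$ is a link of order~$n$. This proves~(c). Finally, (d) follows from Lemma~\ref{l:An} and Corollary~\ref{c:rational}, with $\cU$ generated by the sequences listed in that lemma.
\end{proof}

\section{Transitivity for Arnoux--Rauzy shifts}\label{s:AR}
Let $X$ be as in Section~\ref{s:defAR}. Let $M_n$ be the matrix with columns $\bl(\tau_n(a))$, and let $X_n$ be the shift directed by $i_n^{N_n}i_{n+1}^{N_{n+1}}\cdots$. The following lemma replaces balance. It is a variant of the rational independence of the letter frequencies, for which see~\cite{And}.

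\begin{lemma}\label{l:AR}
For all non-zero $\psi,\bv\in\ZZ^\cA$, we have $|\langle\psi,M_n\bv\rangle|\to\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Multiplying the row $\psi$ by the matrix of $\sigma_i$ adds $\psi_i$ to all other entries. Call this the move~$i$, and call a block of moves complete if it contains all letters. Introduce an offset~$o$, which the move $i$ replaces by $o-\psi_i$. This move replaces the number $\psi_i+o$ by the old value of~$o$, and fixes the numbers $\psi_a+o$ for $a\ne i$. As long as $\psi$ has entries of both signs, $o$ is strictly between the least and the largest of these numbers. Each complete block then decreases the integer $\max_a\psi_a-\min_a\psi_a$. Therefore, after a number of complete blocks bounded in terms of~$\psi$, no opposite signs remain. After one more complete block, and from then on, all entries are non-zero and have the same sign.

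The matrix of $\sigma_i$ acts on the column $\bv$ by replacing $v_i$ with $\sum_av_a$. On the non-zero vector $(\sum_{b\ne a}v_b)_a$, this induces the move~$i$. Once all entries of the latter vector are positive (or all negative), so is $\sum_av_a$. After one more complete block, so are all entries of~$\bv$.

For large $n$, we can thus write $M_n=M'M''M'''$, where each of $\psi M'$ and $M'''\bv$ has non-zero entries of constant sign, and where the number of complete blocks in $M''$ tends to infinity.
\end{proof}

We use the scale $L_n=\max_a|\tau_n(a)|$. The vector of lengths $|\tau_n(a)|$ is obtained from $\bone$ by the above moves. These moves preserve the property that the sum of any two entries with different indices is at least the largest entry. Since $i_n\ne i_{n-1}$, this gives
\begin{equation}\label{e:long}
|\tau_n(i_n)|\ge L_n/2.
\end{equation}
The words of $X_n$ contain $i_n$ in each factor of length~$2$. Hence, with the notation $x^\tau=(x^{\tau(a)})_{a\in\cA}$,
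\begin{equation}\label{e:decay}
\big|(\alpha_j^{\tau_n})^{z_{[0,l)}}\big|\le|\alpha_j|^{\lfloor l/2\rfloor L_n/2}\qquad(z\in X_n,\ l\ge0).
\end{equation}

As $\tau_n(a)$ is a prefix of $\tau_{n+1}(a)$, the limit $z^a=\lim_{n\to\infty}\tau_n(a)\in X$ exists. We have $z^a=\tau_n(z^{a,n})$, where $z^{a,n}\in X_n$ starts with~$a$. The word $\tau_n(i_n)$ is a suffix of each $\tau_{n+1}(b)$. Therefore $\tau_n(i_n)z^a$ is legal, and the words $\tau_n(i_n)$ are suffixes of one word $y\in X^-$. This is the only special word, by \eqref{e:special}. We define $\Psi$ with $z^{y,a}=z^a$ and $a_y=a_0$.

Starting from $w^{(0)}=w$, we desubstitute
\[
w^{(n)}=i_n^{N'_n}\,\sigma_{i_n}^{N_n}(w^{(n+1)}),\qquad0\le N'_n\le N_n,\quad w^{(n+1)}\in X_{n+1}.
\]
Then $w=p_n\tau_n(w^{(n)})$ with $|p_n|\le\sum_a|\tau_n(a)|\le dL_n$. For $w=z^{a_0}$, we take $N'_n=0$.

For a substitution $\tau$, let $J_\tau(x)$ be the matrix with columns $\bc(\tau(a);x)$, which is its abelianized Fox Jacobian. We have $\bc(\tau(z);x)=J_\tau(x)\,\bc(z;x^\tau)$ and $J_{\tau\tau'}(x)=J_\tau(x)J_{\tau'}(x^\tau)$. For $\sigma=\sigma_i^N$,
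\begin{equation}\label{e:J}
J_\sigma(x)\,\be_i=\be_i,\qquad J_\sigma(x)\,\be_a=\be_a+\frac{x_a-x_ax_i^N}{1-x_i}\,\be_i\quad(a\ne i).
\end{equation}
If $\tau$ is a product of substitutions $\sigma_i$, then $J_\tau(x)$ is thus a polynomial matrix of determinant~$1$. It maps $Y(x^\tau)$ onto~$Y(x)$. We first treat one particular word.

\begin{lemma}\label{l:ray}
Let $w=z^{a_0}$ and $q=1$. The conditions of Proposition~\ref{p:glue} hold for $\cM_n=\{x_j(s)^{\tau_n(a)}:1\le j\le m,\,a\in\cA\}$, when $A_n(s)$ is the image of the standard frame at $(x_j(s)^{\tau_n})_j$ by the matrices $J_{\tau_n}(x_j(s))$.
\end{lemma}

\begin{proof}
For a product $\gamma_ns^{\bN_n}$ of generators of~$R'$, each row of $\bN_n$ is of the form $M_n(\bv+v'N_n\be_{i_n})$ with fixed $\bv\in\ZZ^\cA$, $v'\in\ZZ$. Its sum is the corresponding coordinate of the image of $\gamma_n$ in~$\ZZ^\rho$. If this sum is bounded, then so is $v'N_n$ by \eqref{e:long}. The vector $\bv+v'N_n\be_{i_n}$ is then constant, hence zero by Lemma~\ref{l:AR}. This proves~(a). For generators of $R$ we have $v'=0$, and Lemma~\ref{l:AR} gives~(b). Condition (c) holds by \eqref{e:J}, with $P_n=\prod_j(1-x_j(s)^{\tau_n(a_0)})$. The entries of $A_n(1)^{-1}\Psi$ are coordinates of the vectors $\bc(z^{a,n};\alpha_j^{\tau_n})$ and of their differences. By \eqref{e:decay}, they lie in $\hat k$ when $\cU$ is generated by the sequences $\alpha_j^{|\tau_n(a)|}$. Corollary~\ref{c:rational} gives~(d).
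\end{proof}

For general $w$, the lengths $|p_n|$ may satisfy accidental linear relations with the lengths $|\tau_n(a)|$, which would violate~(a). We therefore use Lemma~\ref{l:ray} only for the linear part of~$\Psi$, and show directly that the translation part has no poles.

\begin{proposition}\label{p:AR}
If $X$ is an Arnoux--Rauzy shift, then $H$ is transitive for each $w\in X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a rational section.}
We use coordinates $(x,t)=(x_j,t_j)_{1\le j\le m}$ with $x_j\in(\CC^*)^\cA$ and $t_j\in\CC^*$. Let $\bu_n=(\alpha_j^{\tau_n},\alpha_j^{|p_n|})_j$. Given~$\omega$, consider the monomials in $(x,t)$ whose value at $\bu_n$ is constant, and let $\bT_\omega$ be the set where they take these constant values. This is a coset of a torus, and it contains $\bu_n$ for most~$n$. By \eqref{e:unit}, evaluation at $(\bu_n)$ identifies $K(\bT_\omega)$ with the field $k$ generated by the coordinates of~$(\bu_n)$.

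The map $\bc\mapsto\bc(p_n;\alpha_j)+\alpha_j^{|p_n|}J_{\tau_n}(\alpha_j)\,\bc$ is a bijection $Y(\alpha_j^{\tau_n})\to Y(\alpha_j)$ whose coefficients have height $O(L_n)$. The preimage $\Psi_n$ of $\Psi$ under these maps has origins and basis vectors
\begin{equation}\label{e:Psin}
\bc(w^{(n)};x_j)\quad\text{and}\quad t_j^{-1}\big(\bc(z^{a,n};x_j)-\bc(z^{a_0,n};x_j)\big),
\end{equation}
evaluated at $(x,t)=\bu_n$. By \eqref{e:decay} and Corollary~\ref{c:rational}, there is a rational map $\xi_\omega$ on~$\bT_\omega$, whose value at $(x,t)$ is a frame at $x$ modulo~$H$, such that $\Psi_nH=\xi_\omega(\bu_n)$ for most~$n$.

\smallskip
\emph{Step 2: reduction to hypersurfaces.}
By Lemma~\ref{l:AR} and the unimodularity of~$M_n$, the map $s\mapsto(x_j(s)^{\tau_n})_j$ is, for most~$n$, an isomorphism from $\bT$ onto the projection of $\bT_\omega$ to the $x$-coordinates. For such~$n$, we get a surjective smooth morphism $\bT_\omega\to\bT$, and the matrices $J_{\tau_n}$ turn $\xi_\omega$ into a rational section of the pullback of~$\cP/H$.

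Let $\bar H$ be the group generated by $H$ and all translations. The coset $\Psi\bar H$ is the preimage in $G$ of the Zariski closure over $K$ of the linear part of~$\Psi$. It is thus the same for $w$ and for~$z^{a_0}$, and so is~$\bar H$. By \eqref{e:Psin}, the maps $\xi_\omega$ of these two words agree modulo~$\bar H$, up to multiplying the basis vectors by~$t_j^{-1}$. Lemma~\ref{l:ray} and Proposition~\ref{p:glue} therefore show that $\xi_\omega\bar H$ is regular outside a subvariety $B\subset\bT_\omega$ of codimension at least~$d$.

Over $\bT_\omega\setminus B$, the map $\xi_\omega$ is then a rational section of a bundle with fibre $\bar H/H$. This fibre is a quotient of the vector group of translations, hence an affine space. By Hartogs' theorem, such a section extends across subvarieties of codimension at least~$2$. In view of Proposition~\ref{p:top}, it remains to show that every hypersurface of $\bT_\omega$ contains a point at which $\xi_\omega$ is regular.

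\smallskip
\emph{Step 3: regularity for small $x$.}
In \eqref{e:Psin}, replace the words $w^{(n)}$ and $z^{a,n}$ by their limits along~$\omega$. As $z^{a,n}$ starts with~$a$, this defines a holomorphic frame $\Psi_\omega(x,t)$ on the set
\[
\mathcal D:=\{(x,t):|x_{j,a}|<\varepsilon\ \text{for all}\ j,a\},
\]
where $\varepsilon>0$ depends only on~$d$. By \eqref{e:decay}, we have $\Psi_\omega(\bu_n)=\Psi_n$ in~$G(\Omega)$.

In homogeneous coordinates, the equality $gH=\xi_\omega(x,t)$ is expressed by polynomial equations $Q(x,t,g)=0$ over~$K$. Expand $Q(x,t,\Psi_\omega(x,t))$ as a series of monomials, which converges absolutely on~$\mathcal D$. At $(\bu_n)$, the valuations of its terms tend to infinity by \eqref{e:decay}, and its sum is $0$ in~$\Omega$. Collect the terms that are proportional on~$\bT_\omega$. By \eqref{e:gauss}, each of the resulting finite sums vanishes. Hence $\xi_\omega=\Psi_\omega H$ on $\mathcal D\cap\bT_\omega$, and $\xi_\omega$ is regular there.

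\smallskip
\emph{Step 4: enlarging the domain.}
Write $i=i_n$ and $\sigma=\sigma_i^{N_n}$. Define, for each component~$j$,
\[
\varphi_n(x,t):=\big(x_j^\sigma,\,t_j\,x_{j,i}^{N'_n}\big)_j,\qquad\Theta_n(x):\ \bc\mapsto\bc(i^{N'_n};x_j)+x_{j,i}^{N'_n}J_\sigma(x_j)\,\bc.
\]
For all $x$, the map $\Theta_n(x)$ sends frames at $(x_j^\sigma)_j$ bijectively to frames at~$x$. We have $\bu_{n+1}=\varphi_n(\bu_n)$, and $\Psi_n=\Theta_n\Psi_{n+1}$ at~$\bu_n$. By \eqref{e:J}, the entries of $\varphi_n$ and $\Theta_n$ are fixed rational expressions in $x$, $t$, $x_{j,i}^{N_n}$ and~$x_{j,i}^{N'_n}$.

Consider the $K$-algebra of sequences of functions on $\bT_\omega$ generated by these quantities and their inverses. We claim that evaluation at $\bu_n$ is injective on it. A product of generators is a fixed monomial times $\prod_jx_{j,i}^{e_{j,n}}$. If its value at $\bu_n$ is constant, then $|\tau_n(i)|\sum_je_{j,n}\bk_j=O(L_n)$. By \eqref{e:long}, $\sum_je_{j,n}\bk_j$ is then constant. This vector determines the function $\prod_jx_{j,i}^{e_{j,n}}$ on $\bT_\omega$ up to a root of unity in~$K$. So the product is a fixed function on~$\bT_\omega$, and is therefore constant. The claim now follows from \eqref{e:unit}.

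Let $\omega+1$ be the image of $\omega$ by $n\mapsto n+1$. By the claim, we have for most~$n$
\[
\varphi_n(\bT_\omega)\subset\bT_{\omega+1}\quad\text{and}\quad\xi_\omega=\Theta_n\cdot(\xi_{\omega+1}\circ\varphi_n).
\]
The composition is defined because $\xi_{\omega+1}$ is regular at $\bu_{n+1}$. Hence $\xi_\omega$ is regular at each point that $\varphi_n$ maps to a regular point of~$\xi_{\omega+1}$. We iterate this $r$ times and apply Step~3 to $\omega+r$. For a suitable~$n$ and $\tau=\sigma_{i_n}^{N_n}\circ\cdots\circ\sigma_{i_{n+r-1}}^{N_{n+r-1}}$, we obtain that $\xi_\omega$ is regular on
\[
\mathcal D_r:=\{(x,t)\in\bT_\omega:|x_j^{\tau(a)}|<\varepsilon\ \text{for all}\ j,a\}.
\]
Since consecutive letters $i_l$ are distinct, we have $|\tau(a)|\ge r/2$ for all $a\in\cA$.

\smallskip
\emph{Step 5: each hypersurface meets some $\mathcal D_r$.}
Suppose that a Laurent polynomial $Q$ on~$\bT_\omega$, with at least two exponents, has no zero in any~$\mathcal D_r$. The character lattice of $\bT_\omega$ contains $\ZZ^{\rho\times\cA}$, in such a way that $x_j^u$ has exponent $\bk_j\otimes\bl(u)$. Let $\mathcal C_r$ be the non-empty open convex cone of real cocharacters that are positive on all $\bk_j\otimes\bl(\tau(a))$.

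If two exponents of $Q$ had lowest weight for some element of~$\mathcal C_r$, then this would hold for an integral $\lambda\in\mathcal C_r$. The part of lowest weight of $Q$ would have a zero $\bu\in\bT_\omega$. By Hurwitz's theorem, $Q$ would have zeros $\lambda(\zeta)\bu'$ with $\bu'$ close to $\bu$ and $\zeta\in\CC^*$ arbitrarily small. These points lie in~$\mathcal D_r$, which is excluded.

Thus a single exponent $\mu_0$ has lowest weight throughout~$\mathcal C_r$. If $\mu$ is another exponent, then $\mu-\mu_0$ is a non-trivial non-negative combination of the $\bk_j\otimes\bl(\tau(a))$, by Farkas' lemma. Apply a fixed integer linear form on $\ZZ^\rho$ that is positive on all~$\bk_j$. We obtain a non-zero vector in the cone spanned by the $\bl(\tau(a))$, and it belongs to a finite subset of $\QQ^\cA$ that does not depend on~$r$. The vectors $\bl(\tau(a))$ form a basis of~$\ZZ^\cA$, so the coordinates of our vector in this basis are non-negative rationals with bounded denominators. Its norm is therefore at least a positive constant times~$r$. This is impossible for large~$r$.
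\end{proof}

Propositions~\ref{p:bal} and~\ref{p:AR} give Theorem~\ref{t:trans}, which completes the proof of Theorem~\ref{t:main}.

\end{document}
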